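# The fourth moment and the value distribution of the Hurwitz zeta function with an irrational shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\zeta(s,\alpha)$ be the Hurwitz zeta function, where $\alpha\in(0,1)$ is irrational and not a Liouville number. We prove an asymptotic formula with a power saving for its fourth moment on the critical line. The leading term is $2T(\log T)^2$, as conjectured by Heap and Sahay. We also prove their conjecture that $\zeta(\frac12+it,\alpha)/\sqrt{\log T}$ is asymptotically Gaussian for almost every $\alpha$. A central ingredient is the bound for linear exponential sums over $\mathrm{SL}(2,\mathbb Z)$ which Strömbergsson, Södergren and Vishe obtained by the delta symbol method.

## 1. Introduction

Much of what is known about the size of the Riemann zeta function on the critical line is expressed through moments and limit laws. Ingham [In] proved that its fourth moment is asymptotic to $T(\log T)^4/2\pi^2$, Heath-Brown [HB] found the lower order terms with a power saving, and Selberg showed that its logarithm is asymptotically Gaussian. These results reflect the Euler product. See [Ti] for background.

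The simplest zeta function without an Euler product is that of Hurwitz,
$$\zeta(s,\alpha)=\sum_{n\ge0}(n+\alpha)^{-s}\qquad(0<\alpha<1).$$
For rational $\alpha$ it can be expressed through Dirichlet $L$-functions, and its fourth moment is again asymptotic to a positive multiple of $T(\log T)^4$ [Sa]. For irrational $\alpha$, Heap and Sahay predicted a different behaviour. They conjectured [HS, Conjecture 1] that for every positive integer $k$,
$$\int_T^{2T}|\zeta(\tfrac12+it,\alpha)|^{2k}\,dt\sim k!\,T(\log T)^k,\tag{1.1}$$
if $\alpha$ is algebraic of degree at least $k$, or transcendental with irrationality exponent $2$. They also conjectured [HS, Conjecture 2] that for almost every $\alpha$ the values themselves, rather than their logarithms, are asymptotically Gaussian.

In this paper we prove the case $k=2$ of the first conjecture, for a larger class of $\alpha$, and we prove the second conjecture. To our knowledge, neither the asymptotics of the fourth moment nor the limit law was known for any irrational $\alpha$. Andersson [An] had obtained the case $k=2$ with an additional average over $\alpha$ (see [HS, §1]).

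We need some notation. We say that $\alpha$ is *of type* $\kappa\ge1$ if there is $c>0$ such that
$$\|q\alpha\|_{\mathbb Z}\ge cq^{-\kappa}\qquad\text{for all }q\in\mathbb Z^+,\tag{1.2}$$
where $\|\cdot\|_{\mathbb Z}$ is the distance to the nearest integer. Every irrational number which is not a Liouville number is of some type. Let $\gamma$ be Euler's constant, and put
$$\gamma_\alpha=-\frac{\Gamma'(\alpha)}{\Gamma(\alpha)},\qquad \mathcal L_\alpha(t)=\log\frac t{2\pi}+\gamma+\gamma_\alpha .$$
A theorem of Rane (see [HS, §1]) states that for every $\alpha$,
$$\int_0^T|\zeta(\tfrac12+it,\alpha)|^2\,dt=\int_0^T\mathcal L_\alpha(t)\,dt+O(T^{1/2}\log T).\tag{1.3}$$
The strongest earlier result on the fourth moment is the following.

**Theorem 1.1** (Heap and Sahay [HS]). *If $\alpha\in(0,1)$ is of some type $\kappa<2$, then $\int_T^{2T}|\zeta(\frac12+it,\alpha)|^4\,dt\ll T(\log T)^2$.*

Our first main theorem gives an asymptotic formula, with no restriction on the type.

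**Theorem 1.2.** *Let $\alpha\in(0,1)$ be of type $\kappa$, and set $\delta_0=10^{-5}\kappa^{-3}$. Then there is a real constant $C_\alpha$ such that for $T\ge2$,*
$$\int_0^T|\zeta(\tfrac12+it,\alpha)|^4\,dt=\int_0^T\bigl(2\mathcal L_\alpha(t)^2+C_\alpha\bigr)\,dt+O\bigl(T^{1-\delta_0}\bigr),$$
*where the implied constant depends only on $\alpha$ and $\kappa$.*

We add three comments. First, the theorem gives (1.1) with $k=2$ for every $\alpha$ covered by the conjecture, and in particular for all algebraic irrationals. It also answers the question in [HS, §1] of whether the behaviour changes when the irrationality exponent is $3$ or $4$: it does not change for any finite exponent.

Second, the constant is
$$C_\alpha=c_\alpha-\zeta(2)-\zeta(2,\alpha),$$
where $c_\alpha$ is the sum in (5.5) below. We have not tried to optimize $\delta_0$.

Third, some Diophantine condition is necessary. For each $n$, consider the set of $\alpha$ for which the fourth moment exceeds $T(\log T)^3$ for some $T>n$. This set is open, and by [Sa] it contains the rationals. By Baire's theorem, the conclusion of Theorem 1.2 therefore fails for a residual set of $\alpha$.

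Our second main theorem is the counterpart of Selberg's central limit theorem.

**Theorem 1.3.** *For Lebesgue almost every $\alpha\in(0,1)$ the following holds. For every Borel set $S\subset\mathbb C$ whose boundary has measure zero,*
$$\lim_{T\to\infty}\frac1T\operatorname{meas}\Bigl\{t\in[T,2T]:\frac{\zeta(\frac12+it,\alpha)}{\sqrt{\log T}}\in S\Bigr\}=\frac1\pi\iint_Se^{-x^2-y^2}\,dx\,dy .$$

This is the complex Gaussian law with variance $\log T$ predicted in [HS]. (The density displayed there gives variance $1$ to each real coordinate; the normalization above is the one compatible with (1.1) and (1.3).) The two theorems together determine the fractional moments.

**Corollary 1.4.** *For almost every $\alpha\in(0,1)$ and all real $0\le k\le2$,*
$$\int_T^{2T}|\zeta(\tfrac12+it,\alpha)|^{2k}\,dt\sim\Gamma(k+1)\,T(\log T)^k .$$

We do not obtain (1.1) for $k\ge3$, and the proof of Theorem 1.3 does not exhibit a specific $\alpha$.

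The main idea comes from work of Strömbergsson, Södergren and Vishe [SSV] on unipotent orbits in quotients of $\mathrm{SL}(2,\mathbb R)\ltimes(\mathbb R^2)^k$. They reduce effective equidistribution to cancellation in sums of a linear phase over $\mathrm{SL}(2,\mathbb Z)$, and prove this cancellation by the delta symbol method of [DFI]. Sums of the same kind are present in the fourth moment. After the functional equation is applied, the off-diagonal terms take the form
$$\sum_{m_1m_2-m_3m_4=h}e^{-2\pi i\alpha(m_1+m_2-m_3-m_4)}\,W(m_1,m_2,m_3,m_4).$$
A power saving in these sums lets us evaluate the dual half of an approximate functional equation slightly beyond its natural length. The other half is then short enough for its off-diagonal terms to be bounded by counting.

The paper is arranged as follows. Section 3 collects consequences of (1.2) and of the functional equation. In Section 4 we bound the exponential sum above, in boxes of arbitrary shape. In Section 5 we prove Theorem 1.2. In Section 6 we view the zeta function as a dyadic martingale in the variable $\alpha$. The estimates of Section 5 control its square function, and this leads to Theorem 1.3 and Corollary 1.4.

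## 2. Some notation

We write $e(x)=e^{2\pi ix}$, $\tau=t/2\pi$ and $\Lambda=\{n+\alpha:n\in\mathbb Z_{\ge0}\}$. The letter $\lambda$ always denotes an element of $\Lambda$, and $m$ a positive integer. The divisor function is $d(\cdot)$. For a vector, $\|\cdot\|_{\mathbb Z}$ is the distance to the nearest integer vector. Implied constants may depend on $\alpha$, $\kappa$ and an arbitrarily small $\varepsilon>0$, unless we say otherwise. A quantity is *negligible* if it is $O_A(T^{-A})$ for every $A$, where $t\asymp T$.

For $x\in\mathbb R_{>0}^{2k}$ we set
$$\mathsf N(x)=x_1\cdots x_{2k},\qquad \mathsf R(x)=\frac{x_1\cdots x_k}{x_{k+1}\cdots x_{2k}},\qquad \mathsf L(x)=\sum_{i\le k}x_i-\sum_{i>k}x_i .$$
A quadruple $x$ is *trivial* if $(x_3,x_4)$ is a permutation of $(x_1,x_2)$. It is *disjoint* if $\{x_1,x_2\}\cap\{x_3,x_4\}=\emptyset$, and *mixed* if it is neither trivial nor disjoint. We write $\sum^*$ for a sum over disjoint quadruples of positive integers.

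Finally, $\mathbb E_Tg=T^{-1}\int_T^{2T}g(t)\,dt$. The mean value theorem for Dirichlet polynomials [IK, Theorem 9.1] gives
$$\mathbb E_T\Bigl|\sum_{m\le CT}a_mm^{it}\Bigr|^2\ll_C\sum_m|a_m|^2.\tag{2.1}$$

## 3. Preliminary steps

### 3.1. The Diophantine condition

Up to the end of Section 6.1 we fix $\alpha$ of type $\kappa$. We set
$$\nu=\frac1{\kappa+1},\qquad\rho=\frac1{6\kappa+12},\qquad\theta=\frac\rho{24},\qquad\delta=\frac{\theta\nu}2,\qquad\eta=\frac\delta{20}.$$

**Lemma 3.1.** *For all $D,u,U>0$,*
$$\#\{1\le\ell\le D:\|\ell\alpha\|_{\mathbb Z}\le u\}\ll Du^{1/\kappa},\tag{3.1}$$
$$\sum_{1\le\ell\le D}\bigl(1+U\|\ell\alpha\|_{\mathbb Z}\bigr)^{-1}\ll DU^{-\nu}.\tag{3.2}$$

*Proof.* Adjoin $0$ to the set in (3.1). By (1.2), any two elements then differ by at least $(c/2u)^{1/\kappa}$, which proves (3.1). The sum in (3.2) is therefore $\ll Du^{1/\kappa}+D/(Uu)$, and we take $u=U^{-\kappa\nu}$. $\square$

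### 3.2. Approximate functional equations

Let $F(s)=\sum_me(-m\alpha)m^{-s}$. The series converges for $\operatorname{Re}s>0$, and $F$ is entire, with polynomial growth in vertical strips. Hurwitz's formula [Ap, Theorem 12.6] and Stirling's formula give
$$\zeta(\tfrac12+it+z,\alpha)=\omega(t)\,\tau^{-z}F(\tfrac12-it-z)\Bigl(1+O\Bigl(\frac{1+|z|^2}t\Bigr)\Bigr)+O(e^{-t})\tag{3.3}$$
for large $t$, $|\operatorname{Re}z|\le1/\log t$ and $|z|\le t^{1/10}$. Here $\omega(t)=\exp(-it\log\tau+it+\pi i/4)$. In the same range we have van der Corput's bound
$$|\zeta(\tfrac12+it+z,\alpha)|+|F(\tfrac12-it-z)|\ll t^{1/6+\varepsilon}.\tag{3.4}$$
(The proof of [Ti, Theorem 5.12] applies with $n+\alpha$ in place of $n$, and the bound for $F$ then follows from (3.3).)

Fix a smooth real function $V$ on $\mathbb R_{>0}$ with $V(x)=1$ for $x\le\frac12$ and $V(x)+V(1/x)=1$. Then $G(z)=-\int_0^\infty V'(x)x^z\,dx$ is entire, even and rapidly decreasing in vertical strips. Moreover $G(0)=1$ and
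$$V(x)=\frac1{2\pi i}\int_{(1)}x^{-z}G(z)\frac{dz}z .$$
For $k\in\{1,2\}$ define the following sums over $2k$-tuples:
$$A_k(X)=\sum_{\boldsymbol\lambda}\frac{\mathsf R(\boldsymbol\lambda)^{-it}}{\sqrt{\mathsf N(\boldsymbol\lambda)}}V\Bigl(\frac{\mathsf N(\boldsymbol\lambda)}X\Bigr),\qquad B_k(Y)=\sum_{\mathbf m}\frac{e(-\alpha\mathsf L(\mathbf m))\,\mathsf R(\mathbf m)^{it}}{\sqrt{\mathsf N(\mathbf m)}}V\Bigl(\frac{\mathsf N(\mathbf m)}Y\Bigr).$$
The next lemma is an unbalanced form of the identity used by Heath-Brown [HB] for the Riemann zeta function.

**Lemma 3.2.** *For $k\in\{1,2\}$, large $t$, $t^{-4}\le X\le t^4$ and $XY=\tau^{2k}$,*
$$|\zeta(\tfrac12+it,\alpha)|^{2k}=A_k(X)+B_k(Y)+O(t^{-1/4}).$$

*Proof.* Put
$$\mathcal Z(z)=\zeta(\tfrac12+it+z,\alpha)\,\zeta(\tfrac12-it+z,\alpha),\qquad\mathcal F(z)=F(\tfrac12-it+z)\,\overline{F(\tfrac12-it+\bar z)}.$$
Then $A_k(X)=\frac1{2\pi i}\int_{(1)}\mathcal Z(z)^kX^zG(z)\frac{dz}z$, and $B_k(Y)$ is the same integral with $\mathcal F$ and $Y$.

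Move the first contour to $\operatorname{Re}z=-1/\log t$. The pole at $0$ contributes $|\zeta(\frac12+it,\alpha)|^{2k}$. The poles at $\frac12\pm it$ and the range $|z|>t^{1/10}$ contribute negligibly. On the rest of the new line, (3.3) and (3.4) give
$$\mathcal Z(z)^kX^z=\mathcal F(-z)^kY^{-z}+O\bigl((1+|z|^2)\,t^{-1/3+\varepsilon}\bigr).$$
After the substitution $z\mapsto-z$, the new integral is thus $-B_k(Y)+O(t^{-1/4})$. $\square$

**Lemma 3.3.** *Let $w\in C_c^\infty(\mathbb R_{>0})$ and $1\le M\le t$, and put $D(t)=\sum_mw(m/M)e(-m\alpha)m^{-1/2+it}$. Then $D(t)\ll t^{1/6+\varepsilon}$ and*
$$\omega(t)D(t)=\sum_\lambda w\Bigl(\frac\tau{\lambda M}\Bigr)\lambda^{-1/2-it}+O(t^{-3/4}).$$
*The constants depend on $w$ only through its support and bounds for finitely many derivatives.*

*Proof.* With $\widetilde w$ the Mellin transform of $w$, we have
$$D(t)=\frac1{2\pi i}\int_{(0)}F(\tfrac12-it+z)M^z\widetilde w(z)\,dz .$$
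Now (3.4) gives the first claim. By (3.3), we may replace $\omega(t)F(\frac12-it+z)$ by $\tau^{-z}\zeta(\frac12+it-z,\alpha)$, at a total cost $O(t^{-3/4})$. We then move the contour to $\operatorname{Re}z=-1$, past a negligible residue, and expand the Dirichlet series. $\square$

## 4. Cancellation in a sum over matrices of given determinant

We use the following result, which is the case $N=B=1$ of [SSV, Proposition 5.1]. We identify $\mathbf a\in\mathbb R^4$ with the matrix $\left(\begin{smallmatrix}a_1&a_2\\a_3&a_4\end{smallmatrix}\right)$.

**Proposition 4.1** (Strömbergsson, Södergren and Vishe). *Let $\boldsymbol\beta\in\mathbb R^4$ and $X\ge1$, and let $w\in C^5(\mathbb R^4)$ be supported in $[-1,1]^4$. Then, with an absolute implied constant,*
$$\sum_{\mathbf a\in\mathrm{SL}(2,\mathbb Z)}e(\boldsymbol\beta\cdot\mathbf a)\,w\Bigl(\frac{\mathbf a}X\Bigr)\ll\|w\|_{C^5}X^2\sum_{q\le X}\frac{d(q)}{q^{3/2}}\Bigl(1+\frac{X\|q\boldsymbol\beta\|_{\mathbb Z}}q\Bigr)^{-1}.$$

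We need a saving for all small determinants, including $0$, and in boxes of any shape. For this the non-disjoint quadruples have to be removed, since the phase is constant along lines on which, for example, $m_2=m_3$.

**Proposition 4.2.** *Let $M_1,\dots,M_4\ge\frac12$ and $P=(M_1M_2M_3M_4)^{1/2}$, and let $W\in C^5(\mathbb R^4)$ be supported in $[1,2]^4$. For every integer $h$ with $|h|\le P^\delta$,*
$$S_h:=\sideset{}{^*}\sum_{m_1m_2-m_3m_4=h}e(-\alpha\mathsf L(\mathbf m))\,W\Bigl(\frac{m_1}{M_1},\dots,\frac{m_4}{M_4}\Bigr)\ll\|W\|_{C^5}P^{1-\delta}.$$

*Proof.* We may assume that $\|W\|_{C^5}=1$, that $P$ is large and that the sum is not empty. Then $M_1M_2\asymp M_3M_4\asymp P$. We may interchange the indices $1,2$, the indices $3,4$, or the two pairs; in the last case we also conjugate and replace $h$ by $-h$. So we can arrange that $M_2=\min_iM_i$ and $M_3\le M_4$. Put $U=M_4/M_2\ge1$.

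The restriction of $W$ to any line has total variation $O(1)$. Hence, if $x$ is an affine map and $j$ runs over $O(K)$ consecutive integers, with $K\ge1$, partial summation gives
$$\sum_je(j\beta)W(x(j))\ll K\bigl(1+K\|\beta\|_{\mathbb Z}\bigr)^{-1}.\tag{4.1}$$
The right side is $\gg1$, so (4.1) stays true if $O(1)$ values of $j$ are omitted.

*Case 1: $h\ne0$ and $U<P^\theta$.* We have $P\asymp M_3M_4\le U^2M_2^2$, $M_1\asymp P/M_2$ and $M_2\le P^{1/2}$. It follows that
$$U^{-1}P^{1/2}\ll M_i\ll UP^{1/2}\qquad(1\le i\le4).$$
In a solution which is not disjoint, some $m_i$ divides $h$. This is impossible, since $M_i>|h|$. We may therefore drop the star.

Every integer matrix of determinant $h$ has a unique factorization
$$\begin{pmatrix}m_1&m_3\\m_4&m_2\end{pmatrix}=\mathbf a\begin{pmatrix}r&b\\0&s\end{pmatrix},\qquad\mathbf a\in\mathrm{SL}(2,\mathbb Z),\quad r>0,\quad rs=h,\quad0\le b<|s|.$$
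There are at most $h^2$ triples $(r,s,b)$. Fix one. Then
$$\mathsf L(\mathbf m)=(r-b)(a_1-a_3)+s(a_4-a_2),$$
so the phase is $e(\boldsymbol\beta\cdot\mathbf a)$ for a vector $\boldsymbol\beta$ with $\beta_2=s\alpha$.

Put $X=4\max_iM_i$, so that $P^{1/2}\le X\ll UP^{1/2}$. The inverse of the triangular factor has entries of modulus at most $1$. Hence the weight has the form $w(\mathbf a/X)$, with $w$ supported in $[-1,1]^4$ and $\|w\|_{C^5}\ll(|h|U^2)^5$.

By (1.2) we have $\|q\boldsymbol\beta\|_{\mathbb Z}\gg(q|h|)^{-\kappa}$. Splitting at $Q=X^{1/(\kappa+2)}$, we see that the sum over $q$ in Proposition 4.1 is
$$\ll|h|^\kappa Q^{\kappa+1}X^{-1}+Q^{-1/3}\ll|h|^\kappa P^{-\rho}.$$
Thus $S_h\ll|h|^{7+\kappa}U^{12}P^{1-\rho}$. This suffices, because $12\theta=\rho/2$ and $(8+\kappa)\delta\le\rho/2$.

*Case 2: $h\neq0$ and $U\ge P^\theta$.* Fix $m_2=ga$ and $m_3=gb$, with $(a,b)=1$ and $a\ne b$. The solutions $(m_1,m_4)$, if there are any, form a progression with difference $(b,a)$. Along it $\mathsf L$ changes in steps of $b-a$. Only $O(gU)$ terms meet the support of the weight, and disjointness excludes at most three of them. By (4.1) and (3.2),
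$$S_h\ll\sum_{g\le2M_2}\ \sum_{a\le2M_2/g}\ \sum_{\substack{b\le2M_3/g\\b\ne a}}\frac{gU}{1+U\|(b-a)\alpha\|_{\mathbb Z}}\ll M_2M_3U^{1-\nu}\log P .$$
Since $M_2M_3U\asymp P$ and $\theta\nu=2\delta$, this suffices.

*Case 3: $h=0$.* The solutions are uniquely of the form $\mathbf m=(ga,kb,gb,ka)$ with $(a,b)=1$. Here $\mathsf L(\mathbf m)=(g-k)(a-b)$, and $\mathbf m$ is disjoint exactly when $g\ne k$ and $a\ne b$. Möbius inversion gives
$$S_0=\sum_{r\ge1}\mu(r)\sum_{g\ne k,\ a\ne b}e\bigl(-\alpha r(g-k)(a-b)\bigr)\,W\Bigl(\frac{rga}{M_1},\frac{rkb}{M_2},\frac{rgb}{M_3},\frac{rka}{M_4}\Bigr).$$
For fixed $r$, split the variables into $O((\log P)^4)$ dyadic boxes, of sizes $g_0,k_0,a_0,b_0$ with $g_0k_0a_0b_0\asymp P/r^2$. Each box contributes $O(P/r^2)$ trivially.

By symmetry, suppose that $g_0$ is the largest of the four sizes, and apply (4.1) to the sum over $g$. The integer $r|a-b|$ is positive and $O(r\max(a_0,b_0))$, and it takes each value $O(\min(a_0,b_0))$ times. So by (3.2) the box contributes
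$$\ll k_0g_0\cdot ra_0b_0\,g_0^{-\nu}\ll\frac Pr\Bigl(\frac P{r^2}\Bigr)^{-\nu/4}.$$
The geometric mean of the two bounds is $P^{1-\nu/8}r^{-3/2+\nu/4}$. Summing over the boxes and over $r$, we get $S_0\ll P^{1-\nu/8}(\log P)^4\ll P^{1-\delta}$. $\square$

## 5. The contributions from trivial, disjoint and mixed quadruples

Let $T$ be large. Let $\Phi\ge0$ be smooth and supported in $[\frac12,3]$, with $\Phi^{(j)}\ll_jT^{j\eta}$ for $j\ge0$. Write
$$\langle g\rangle=\frac1T\int g(t)\Phi(t/T)\,dt .$$
If $g^{(j)}\ll_jT^{-j}$ for all $j\ge0$, then integration by parts shows that
$$\langle g(t)x^{it}\rangle\ \text{ is negligible whenever }\ |\log x|\ge T^{-1+2\eta}.\tag{5.1}$$

### 5.1. Bounds involving a general weight

We call a smooth function $W(x,t)$ on $\mathbb R_{>0}^4\times[T/2,3T]$ *admissible* if it and each of its derivatives with respect to $\log x_1,\dots,\log x_4,\log t$ is bounded independently of $T$.

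**Lemma 5.1.** *If $W$ is admissible and supported in $\mathsf N(x)\ll T^{2-6\eta}$, then*
$$\sum_{\boldsymbol\lambda\ \mathrm{non\text{-}trivial}}\frac{\langle W(\boldsymbol\lambda,t)\,\mathsf R(\boldsymbol\lambda)^{-it}\rangle}{\sqrt{\mathsf N(\boldsymbol\lambda)}}\ll T^{-\eta/(2\kappa)}.$$

*Proof.* Consider a dyadic range $\mathsf N(\boldsymbol\lambda)\asymp P^2$, where $1\ll P\ll T^{1-3\eta}$. By (5.1) we may assume that $|\lambda_1\lambda_2-\lambda_3\lambda_4|\le u$, with $u\asymp T^{-\eta}$. It suffices to show that there are $O(PT^\varepsilon u^{1/\kappa})$ such non-trivial quadruples.

By symmetry let $\lambda_2$ be the smallest entry, and put $\ell=\mathsf L(\boldsymbol\lambda)\in\mathbb Z$. We use a factorization of the kind employed in [HSW]:
$$k:=(\lambda_3-\lambda_2)(\lambda_4-\lambda_2)=\lambda_2\ell-(\lambda_1\lambda_2-\lambda_3\lambda_4).$$
Here $k$ is an integer with $0\le k\ll P$. If $k=0$, say $\lambda_3=\lambda_2$, then $|\lambda_1-\lambda_4|\le u/\alpha<1$ and the quadruple is trivial.

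So $k\ge1$ and $|k-\lambda_2\ell|\le u$. This forces $1\le\ell\ll P/\lambda_2$ and $\|\ell\alpha\|_{\mathbb Z}\le u$. The pair $(\lambda_2,\ell)$ determines $k$, and then determines $\boldsymbol\lambda$ up to $d(k)\ll T^\varepsilon$ choices. By (3.1) the number of such pairs is $\ll\sum_{\lambda_2\ll P}Pu^{1/\kappa}/\lambda_2\ll Pu^{1/\kappa}\log T$. $\square$

**Lemma 5.2.** *If $W$ is admissible and supported in $\mathsf N(x)\ll T^{2+6\eta}$, then*
$$\sideset{}{^*}\sum_{m_1m_2\ne m_3m_4}\frac{e(-\alpha\mathsf L(\mathbf m))}{\sqrt{\mathsf N(\mathbf m)}}\,\langle W(\mathbf m,t)\,\mathsf R(\mathbf m)^{it}\rangle\ll T^{-\eta}.\tag{5.2}$$
*If also $\mathsf N(x)\ge Y_0\ge1$ on the support of $W$, then for each $t$,*
$$\sideset{}{^*}\sum_{m_1m_2=m_3m_4}\frac{e(-\alpha\mathsf L(\mathbf m))}{\sqrt{\mathsf N(\mathbf m)}}\,W(\mathbf m,t)\ll Y_0^{-\delta/4}.\tag{5.3}$$

*Proof.* Use a smooth partition of unity to split the sums into boxes $\prod_i[M_i,2M_i]$, with each $M_i\ge\frac12$ a power of $\sqrt2$. Define $P$ as in Proposition 4.2. There are $O(1+j^3)$ boxes with $P\asymp2^j$. In (5.3) each of them contributes $O(P^{-\delta})$, and only $P\gg Y_0^{1/2}$ occurs. This proves (5.3).

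For (5.2), fix a box and put $h=m_1m_2-m_3m_4$. By (5.1) we may restrict to $0<|h|\ll PT^{-1+2\eta}$. Hence $P\gg T^{1-2\eta}$ and $|h|\ll T^{5\eta}$, and in particular $|h|\le P^\delta$.

For fixed $h$ and $t$, we absorb the factor $\mathsf R(\mathbf m)^{it}=(1+h/(m_3m_4))^{it}$ into the weight. As a function of the variables $m_i/M_i$, it has $C^5$ norm $\ll(1+T|h|/P)^5\ll T^{10\eta}$. By Proposition 4.2, the box contributes $\ll T^{15\eta}P^{-\delta}\ll T^{-3\eta}$. There are $O((\log T)^4)$ boxes. $\square$

### 5.2. Trivial and disjoint quadruples

We apply Lemma 3.2 with $k=2$ and
$$X=\tau^2T^{-6\eta},\qquad Y=\tau^2T^{6\eta}.$$
Let $\operatorname{CT}$ denote the constant term of a Laurent expansion at $z=0$. The trivial quadruples in $A_2(X)$ contribute
$$2\sum_{\lambda,\lambda'}\frac{V((\lambda\lambda')^2/X)}{\lambda\lambda'}-\sum_\lambda\frac{V(\lambda^4/X)}{\lambda^2}.$$
In the first sum we insert the integral formula for $V$ and move the contour to $\operatorname{Re}z=-\frac14$. The second sum is $\zeta(2,\alpha)+O(X^{-1/4})$. Together with Lemma 5.1, this gives
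$$\langle A_2(X)\rangle=\Bigl\langle2\operatorname{CT}\bigl[G(z)\zeta(1+2z,\alpha)^2X^z\bigr]-\zeta(2,\alpha)\Bigr\rangle+O(T^{-\eta/(2\kappa)}).\tag{5.4}$$

In $B_2(Y)$ the trivial quadruples are treated in the same way, and the disjoint ones with $m_1m_2\ne m_3m_4$ are covered by (5.2). The remaining disjoint quadruples contribute $c(Y)$, where
$$c(y)=\sideset{}{^*}\sum_{m_1m_2=m_3m_4}\frac{e(-\alpha\mathsf L(\mathbf m))}{m_1m_2}V\Bigl(\frac{\mathsf N(\mathbf m)}y\Bigr),\qquad c_\alpha:=\lim_{y\to\infty}c(y).\tag{5.5}$$
By (5.3) we have $c(y')-c(y)\ll y^{-\delta/4}$ for large $y\le y'\le2y$. So the limit exists, and $c(Y)=c_\alpha+O(Y^{-\delta/4})$. Interchanging the two pairs shows that $c_\alpha$ is real.

The constant term is unchanged by $z\mapsto-z$, and $G$ is even. Hence, if $\mathcal M$ denotes the contribution of the mixed quadruples,
$$\langle B_2(Y)\rangle=\Bigl\langle2\operatorname{CT}\bigl[G(z)\zeta(1-2z)^2Y^{-z}\bigr]-\zeta(2)+c_\alpha\Bigr\rangle+\mathcal M+O(T^{-\eta}).\tag{5.6}$$

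### 5.3. Mixed quadruples

These contribute to the main term. We evaluate them by comparing two approximate functional equations for the second moment.

**Lemma 5.3.** *We have*
$$\mathcal M=4\langle1\rangle\operatorname{CT}\bigl[G(z)\zeta(1+2z,\alpha)\zeta(1-2z)T^{-6\eta z}\bigr]+O(T^{-\eta}).$$

*Proof.* A mixed quadruple satisfies one of the four equations $m_i=m_j$ with $i\le2<j$. If it satisfies two of them, then three entries equal some $m\ll T^{2/3+2\eta}$ and the fourth is different. In that case $|\log\mathsf R|\gg1/m$, and the contribution is negligible by (5.1). Up to a negligible error we thus have
$$\mathcal M=4\sum_m\frac1m\langle B_1'(Y/m^2)\rangle,$$
where $B_1'$ is the part of $B_1$ coming from pairs of distinct integers.

A pair $x$ of distinct elements of $\mathbb Z^+$, or of $\Lambda$, satisfies $|\log\mathsf R(x)|\gg\mathsf N(x)^{-1/2}$. By (5.1), such pairs contribute negligibly if $\mathsf N(x)\ll T^{3/2}$. In particular we may restrict to $m\le T^{1/3}$.

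For these $m$ put $X_m=m^2T^{-6\eta}$, so that $X_m\cdot Y/m^2=\tau^2$. Two applications of Lemma 3.2 with $k=1$ give
$$B_1(Y/m^2)=A_1(\tau)+B_1(\tau)-A_1(X_m)+O(T^{-1/4}).\tag{5.7}$$
After averaging, only the diagonal terms survive on the right side.

We have $\zeta(1+2z,\alpha)=\frac1{2z}+\gamma_\alpha+O(|z|)$. So for any $x>0$ the diagonal part of $A_1(x)$ equals $\frac12\log x+\gamma_\alpha+E(x)$, where
$$E(x)=\frac1{2\pi i}\int_{(-1/4)}\zeta(1+2z,\alpha)x^zG(z)\frac{dz}z\ll x^{-1/4}.$$
Similarly, the diagonal part of $B_1(y)$ is $\frac12\log y+\gamma+O(y^{-1/4})$. When these formulas are inserted in (5.7), the logarithms and the constants cancel, leaving
$$\langle B_1'(Y/m^2)\rangle=-\langle1\rangle E(X_m)+O(T^{-1/4}).$$

Extending the sum of $E(X_m)/m$ to all $m$ costs $O(T^{-1/6+2\eta})$, and
$$-\sum_{m\ge1}\frac{E(X_m)}m=-\frac1{2\pi i}\int_{(-1/4)}\zeta(1+2z,\alpha)\zeta(1-2z)T^{-6\eta z}G(z)\frac{dz}z .$$
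Move the contour to $\operatorname{Re}z=\frac14$. The pole at $0$ gives the stated constant term, and the new integral is $O(T^{-3\eta/2})$. $\square$

### 5.4. Proof of Theorem 1.2

The three constant terms in (5.4), (5.6) and Lemma 5.3 add up to
$$2\operatorname{CT}\Bigl[G(z)T^{-6\eta z}\bigl(\tau^z\zeta(1+2z,\alpha)+\tau^{-z}\zeta(1-2z)\bigr)^2\Bigr].$$
The function being squared is holomorphic at $z=0$, with value $\mathcal L_\alpha(t)$. Lemma 3.2 therefore gives
$$\bigl\langle|\zeta(\tfrac12+it,\alpha)|^4\bigr\rangle=\bigl\langle2\mathcal L_\alpha(t)^2+C_\alpha\bigr\rangle+O(T^{-\eta/(2\kappa)}).$$
Apply this with $\Phi$ a majorant, and then a minorant, of the indicator function of $[1,2]$, agreeing with it outside intervals of length $T^{-\eta}$. The main term changes by $O(T^{-\eta}(\log T)^2)$, so the same formula holds with $\mathbb E_T$ in place of $\langle\cdot\rangle$. Summing over dyadic intervals proves the theorem, since
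$$\frac\eta{2\kappa}=\frac1{11520\,\kappa(\kappa+1)(\kappa+2)}>\delta_0 .\qquad\square$$

## 6. The limit distribution

### 6.1. Dyadic blocks

Fix $0<\epsilon<\frac12$ and $R\ge4$, and let $\mathcal N=\{n\in\mathbb Z:T^\epsilon\le2^n\le T^{1-\epsilon}\}$. For $n\in\mathcal N$ let $w_n$ be a smooth function supported in $[1/R,R]$, whose derivatives of each order $j\ge0$ are bounded independently of $n$ and $T$. Put
$$D_n(t)=\sum_mw_n(m/2^n)\,e(-m\alpha)\,m^{-1/2+it},\qquad v_n=\int_0^\infty|w_n(x)|^2\frac{dx}x .$$

**Proposition 6.1.** *With implied constants depending on the data just fixed, we have $\mathbb E_T|D_n|^4\ll1$ and*
$$\mathbb E_T\Bigl|\sum_{n\in\mathcal N}\bigl(|D_n|^2-v_n\bigr)\Bigr|^2+\mathbb E_T\Bigl|\sum_{n\in\mathcal N}D_n^2\Bigr|^2\ll\log T .$$

*Proof.* Take $\Phi$ independent of $T$, with $\Phi\ge1$ on $[1,2]$. Then (5.1) also holds for $|\log x|\ge T^{-1+\epsilon/2}$. This covers every ratio of two distinct integers of size $O(T^{1-\epsilon})$. In particular $\langle|D_n|^2\rangle=v_n\langle1\rangle+O(T^{-\epsilon})$.

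Call $n,n'$ *distant* if $2^{|n-n'|}>2R^2$. We claim that, for some $c'>0$,
$$\langle|D_nD_{n'}|^2\rangle=\begin{cases}v_nv_{n'}\langle1\rangle+O(T^{-c'})&\text{if $n,n'$ are distant,}\\O(1)&\text{otherwise.}\end{cases}\tag{6.1}$$

Suppose first that $2^{n+n'}\le T^{1+3\eta}$. Expand the left side, with $m_1,m_3$ coming from $D_n$ and $m_2,m_4$ from $D_{n'}$. The disjoint quadruples are covered by Lemma 5.2, with $Y_0\asymp T^{4\epsilon}$. The mixed ones are negligible, by the first paragraph. Those with $m_1=m_3$ and $m_2=m_4$ give $v_nv_{n'}\langle1\rangle+O(T^{-\epsilon})$. The other trivial quadruples give $O(1)$, and they do not occur if $n,n'$ are distant.

Suppose next that $2^{n+n'}>T^{1+3\eta}$. By Lemma 3.3 we may replace both factors by sums over $\Lambda$, with an error $O(T^{-1/5})$. The resulting weight is admissible and supported in $\mathsf N(x)\ll T^{2-6\eta}$. Lemma 5.1 disposes of the non-trivial quadruples. The trivial ones are evaluated as before, since $\sum_\lambda\lambda^{-1}|w_n(\tau/(2^n\lambda))|^2=v_n+O(T^{-\epsilon})$. This proves (6.1).

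If $n,n'$ are distant, then $\langle D_n^2\,\overline{D_{n'}^2}\rangle$ is negligible, because each of its terms has $|\log\mathsf R|\ge\log4$. Otherwise it is $O(1)$, by (6.1). Only $O(\log T)$ pairs are not distant, and the proposition follows on expanding the squares. $\square$

### 6.2. A martingale in the shift parameter

We now let $\alpha$ vary over $[0,1)$. Put $J=\log T$, $n_0=\lceil\log_2T\rceil$ and
$$f(t,\alpha)=J^{-1/2}\sum_{m\le T}e(-m\alpha)\,m^{-1/2+it}.$$
Let $I_n$ be the half-open dyadic interval of length $2^{-n}$ containing $\alpha$, and let $\beta_n$ be its midpoint. Let $r_n=1$ if $\alpha$ lies in the right half of $I_n$, and $r_n=-1$ otherwise. A function of $\alpha$ has *level $n$* if it depends only on $I_n$.

Let $f_n$ be the average of $f(t,\cdot)$ over $I_n$. Then $f_0=0$. For $0\le n<n_0$, direct integration gives
$$d_n:=f_{n+1}-f_n=r_nJ^{-1/2}\sum_{m\le T}\psi(m/2^n)\,e(-m\beta_n)\,m^{-1/2+it},\qquad\psi(x)=-i\,\frac{\sin^2(\pi x/2)}{\pi x/2}.\tag{6.2}$$
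Note that $\psi(x)\ll\min(x,1/x)$. With $s(y)=(\sin y/y)^2$ we have $|\psi(x)|^2=s(\pi x/2)-s(\pi x)$. So by Frullani's formula,
$$\int_0^\infty|\psi(x)|^2\frac{dx}x=\log2.\tag{6.3}$$
Averaging over $I_{n_0}$ changes $e(-m\alpha)$ by $O(m/T)$. Hence (2.1) gives
$$\mathbb E_T\Bigl|f-\sum_nd_n\Bigr|^2\ll J^{-1}.\tag{6.4}$$

**Lemma 6.2.** *For all $\alpha\in[0,1)$ and all complex numbers $c_n$, with an absolute implied constant,*
$$\mathbb E_T\Bigl|\sum_nc_nd_n\Bigr|^2\ll J^{-1}\sum_n|c_n|^2 .$$

*Proof.* By (2.1) the left side is $\ll J^{-1}\sum_mm^{-1}\bigl(\sum_n|c_n\psi(m/2^n)|\bigr)^2$. Now apply Cauchy's inequality, using $\sum_n|\psi(m/2^n)|\ll1$ and $\sum_mm^{-1}|\psi(m/2^n)|\ll1$. $\square$

In what follows, convergence in probability refers to $t$ chosen uniformly from $[T,2T]$, with $T\to\infty$.

**Lemma 6.3.** *If $\alpha$ is of some type $\kappa$, then in probability*
$$\sum_n|d_n|^2\to1,\qquad\sum_nd_n^2\to0,\qquad\max_n|d_n|\to0 .$$

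*Proof.* Fix $\epsilon$ and $R$ as in Section 6.1. Choose a smooth function $0\le\varphi\le1$, supported in $[1/R,R]$ and equal to $1$ on $[2/R,R/2]$. Since $|2^n(\alpha-\beta_n)|\le\frac12$, Proposition 6.1 applies with
$$w_n(x)=r_n\,\varphi(x)\,\psi(x)\,e\bigl(2^n(\alpha-\beta_n)x\bigr).$$
Put $d_n'=J^{-1/2}D_n$ for $n\in\mathcal N$, and $d_n'=0$ otherwise.

By (6.3), the $v_n$ have a common value $\log2+O(R^{-2})$. Also $\#\mathcal N=(1-2\epsilon)J/\log2+O(1)$. So by Proposition 6.1, $\sum|d_n'|^2$ tends in probability to a constant $1+O(\epsilon+R^{-2})$, and $\sum(d_n')^2$ tends to $0$. Moreover $\mathbb E_T\sum|d_n'|^4\ll J^{-1}$, so that $\max|d_n'|\to0$ in probability.

On the other hand, (2.1) and (6.2) give, for large $T$ and with an absolute constant,
$$\mathbb E_T\sum_n|d_n-d_n'|^2\ll\epsilon+R^{-2}.$$
Since $\mathbb E_T\sum|d_n|^2\ll1$, the lemma follows from Cauchy's inequality on letting $\epsilon\to0$ and $R\to\infty$. $\square$

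We next use the product device of Salem and Zygmund [SZ], in the martingale form due to McLeish [Mc]. Its usual application would give a limit law on average over $\alpha$. Proposition 6.4 below removes that average.

Fix $\xi\in\mathbb C$, and set $A=1+|\xi|^2$ and
$$X_n=\operatorname{Re}\bigl(\bar\xi\,\omega(t)\,d_n\bigr),\qquad\chi_n=\mathbf 1\Bigl(\sum_{j\le n}X_j^2\le A\Bigr),\qquad\Pi_n=\prod_{j<n}(1+i\chi_jX_j).$$
The sequence $\chi_n$ is non-increasing, and $\sum_n\chi_nX_n^2\le A$. Hence $|\Pi_n|^2\le e^A$ for all $n$, $t$ and $\alpha$.

**Proposition 6.4.** *There is $c_\xi>0$, depending only on $\xi$, such that for all large $T$ and all $u>0$,*
$$\operatorname{meas}\bigl\{\alpha\in[0,1):|\mathbb E_T\Pi_{n_0}-1|>u\bigr\}\le4\exp\bigl(-c_\xi u^2J^{1/3}\bigr).$$

*Proof.* In this proof the implied constants depend only on $\xi$. Put $H_n=\chi_n\Pi_n$ and $\Delta_n=\mathbb E_T(H_nX_n)$. Since $\Pi_{n+1}-\Pi_n=iH_nX_n$, we have
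$$\mathbb E_T\Pi_{n_0}-1=i\sum_n\Delta_n .$$
We first show that, for every $\alpha$,
$$\sum_n|\Delta_n|^2\ll J^{-1/3}.\tag{6.5}$$

The bound of Lemma 6.2 holds with $X_n$ in place of $d_n$. By duality, every bounded function $H(t)$ satisfies
$$\sum_n|\mathbb E_T(HX_n)|^2\ll J^{-1}\,\mathbb E_T|H|^2.\tag{6.6}$$
Furthermore $H_{n+1}-H_n=i\chi_{n+1}H_nX_n+(\chi_{n+1}-\chi_n)\Pi_n$, and $\chi_n$ changes value at most once. So for every $t$,
$$\sum_n|H_{n+1}-H_n|^2\le2e^A(A+1).\tag{6.7}$$

Let $K=\lceil J^{1/3}\rceil$. Divide the range of $n$ into $O(J/K)$ intervals of length at most $K$, and let $n^*$ be the first element of the interval containing $n$. Write
$$\Delta_n=\mathbb E_T(H_{n^*}X_n)+\mathbb E_T\bigl((H_n-H_{n^*})X_n\bigr).$$
Applying (6.6) once for each interval gives $\sum_n|\mathbb E_T(H_{n^*}X_n)|^2\ll K^{-1}$. For the second term we use $\mathbb E_TX_n^2\ll J^{-1}$, Cauchy's inequality and (6.7):
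$$\sum_n\bigl|\mathbb E_T\bigl((H_n-H_{n^*})X_n\bigr)\bigr|^2\ll\frac1J\,\mathbb E_T\sum_n|H_n-H_{n^*}|^2\le\frac{K^2}J\,\mathbb E_T\sum_n|H_{n+1}-H_n|^2\ll\frac{K^2}J .$$
This proves (6.5).

By (6.2), $r_nX_n$ has level $n$. Hence $X_n^2$, $\chi_n$ and $\Pi_n$ have level $n$, and so does $r_n\Delta_n$. We now apply the standard exponential inequality for dyadic martingales (cf. [CWW]). If the $a_n$ are real and of level $n$, then integrating out the signs one at a time, starting from the last, and using $\cosh x\le e^{x^2/2}$, we get
$$\int_0^1\exp\Bigl(y\sum_nr_na_n-\frac{y^2}2\sum_na_n^2\Bigr)\,d\alpha\le1\qquad(y\in\mathbb R).$$
If $\sum a_n^2\le v$ everywhere, it follows that $|\sum r_na_n|>u$ only on a set of measure at most $2e^{-u^2/2v}$. Apply this to the real and imaginary parts of $r_n\Delta_n$, using (6.5). $\square$

### 6.3. Proof of Theorem 1.3

Fix $\alpha\in(0,1)$ and put $C=1/\|\alpha\|_{\mathbb Z}$. For $x>CT$ and $t\in[T,2T]$, the derivative of $\tau\log x-\alpha x$ is monotone and stays at distance at least $\frac12\|\alpha\|_{\mathbb Z}$ from the integers. By the Kusmin–Landau inequality and partial summation, the terms with $m>CT$ contribute $O(T^{-1/2})$ to $F(\frac12-it)$. The terms with $T<m\le CT$ have mean square $O(1)$, by (2.1). Together with (3.3) and (6.4), this gives
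$$\mathbb E_T\Bigl|\frac{\zeta(\frac12+it,\alpha)}{\sqrt J}-\omega(t)\sum_nd_n\Bigr|^2\ll J^{-1}.\tag{6.8}$$

Now let $T$ run through the sequence $T_j=e^{\sqrt j}$. The bound in Proposition 6.4 is summable along this sequence. By the Borel–Cantelli lemma, for almost every $\alpha$ we have $\mathbb E_T\Pi_{n_0}\to1$ for all $\xi\in\mathbb Q(i)$. Almost every $\alpha$ is also of type $2$. Fix an $\alpha$ with both properties, and fix $\xi\in\mathbb Q(i)$.

Since $X_n^2=\frac12|\xi|^2|d_n|^2+\frac12\operatorname{Re}(\bar\xi^2\omega^2d_n^2)$, Lemma 6.3 shows that $\sum X_n^2\to\frac12|\xi|^2$ and $\max|X_n|\to0$ in probability. In particular, all $\chi_n$ equal $1$ with probability tending to $1$. For $|x|\le\frac12$ we have $e^{ix}=(1+ix)\exp(-\frac12x^2+O(|x|^3))$. Hence
$$\exp\Bigl(i\sum_nX_n\Bigr)-e^{-|\xi|^2/4}\,\Pi_{n_0}\to0\qquad\text{in probability.}$$
The left side is uniformly bounded, so its mean tends to $0$. In view of (6.8),
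$$\mathbb E_T\exp\Bigl(i\operatorname{Re}\frac{\bar\xi\,\zeta(\frac12+it,\alpha)}{\sqrt J}\Bigr)\to e^{-|\xi|^2/4}.$$

By (1.3) these characteristic functions are equicontinuous in $\xi$, so the limit holds for all $\xi\in\mathbb C$. The limit is the characteristic function of the density $\pi^{-1}e^{-x^2-y^2}$, and Lévy's continuity theorem gives the assertion along the sequence $T_j$.

Finally, let $T_j\le T<T_{j+1}$. Since $T_{j+1}/T_j\to1$, the uniform measures on $[T,2T]$ and $[T_j,2T_j]$ differ by $o(1)$ in total variation, and $\log T/\log T_j\to1$. So the assertion holds as $T\to\infty$ through all real values. $\square$

### 6.4. Proof of Corollary 1.4

Let $\alpha$ be of type $2$ and satisfy the conclusion of Theorem 1.3. The case $k=2$ is contained in Theorem 1.2. For $k<2$, the same theorem shows that the functions $|\zeta(\frac12+it,\alpha)|^{2k}/(\log T)^k$ are uniformly integrable with respect to $\mathbb E_T$. Their means therefore tend to
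$$\frac1\pi\iint_{\mathbb R^2}(x^2+y^2)^ke^{-x^2-y^2}\,dx\,dy=\Gamma(k+1).\qquad\square$$
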